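\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\can}{\lambda_{\mathrm{can}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Bourgeois' contact manifolds can be overtwisted}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
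We construct a supporting open book of a closed contact $5$-manifold $M$ whose
Bourgeois contact structure on $M\times\T^2$ is overtwisted. This disproves the
theorem of Avdek and Zhou that these structures are always tight. The proof
writes down a loose Legendrian unknot and uses no holomorphic curves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

To each open book supporting a closed contact manifold $(M,\xi)$, Bourgeois
\cite{Bo} associated a $\T^2$-invariant contact structure on $M\times\T^2$. We
write $\BO(V,\phi)$ for the result when the page is the Liouville domain $V$ and
the monodromy is $\phi$. Once Borman, Eliashberg and Murphy \cite{BEM} had
defined overtwistedness in all dimensions, Lisi, Marinkovi\'c and Niederkr\"uger
asked whether a Bourgeois structure can ever be overtwisted
\cite[Question 1.2(a)]{LMN}.

The evidence pointed to a negative answer. If $M$ is weakly fillable, then
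$\BO(V,\phi)$ is weakly fillable and hence tight \cite{MNW,LMN}. Bowden,
Gironella and Moreno \cite{BGM} proved tightness whenever $\dim M=3$. Avdek and
Zhou \cite[Theorem 1.1]{AZ} then asserted tightness for every open book in every
dimension, on the basis of a contact homology computation. This article began as
an attempt to simplify their proof. We give no simpler proof, and none can be
given, because the assertion is false.

\begin{theorem}\label{thm:main}
There are a $4$-dimensional Liouville domain $V$ and a compactly supported
symplectomorphism $\phi$ of $V$ for which $\BO(V,\phi)$ is overtwisted.
\end{theorem}

So the question of \cite{LMN} has a positive answer. Together with \cite{BGM},
Theorem \ref{thm:main} determines where the phenomenon begins.

\begin{cor}
The least dimension of an overtwisted Bourgeois contact manifold is seven.
\end{cor}

We make no claim about dimensions nine and above. The tightness of small
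neighborhoods of contact submanifolds, which \cite{AZ} derives as a corollary,
was proved independently in \cite{HMP} and is unaffected.

\subsection{Outline}

The only deep result we use is the criterion of Casals, Murphy and Presas
\cite{CMP}, by which a contact manifold is overtwisted if its standard Legendrian
unknot is loose.

In \S\ref{sec:bourgeois} we build Bourgeois manifolds from loops of Liouville
domains with constant boundary. In \S\ref{sec:cone} we show that a certain
Legendrian cone in $\R\times\C^3$ is loose. In \S\ref{sec:criterion} we describe
a local model, a circle of Legendrian $3$-disks pinched together at one boundary
point, and prove that it is overtwisted. To do so we stretch an unknot slightly
more than once around the circle. Near the pinch it then converges to the loose
cone.

In \S\ref{sec:page} we construct the loop of Liouville domains. Each is obtained
from $T^*\T^2$ by inserting three nodes. One node travels once around a circle,
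and the other two move so as to keep the boundary constant. In \S\ref{sec:proof}
we find the pinched model in the resulting Bourgeois manifold. We also point to
the step of \cite{AZ} that we believe is at fault.

\subsection*{Earlier work}

Sweeping a Legendrian across a Legendrian-foliated submanifold in order to make
it loose is an idea of Murphy, Niederkr\"uger, Plamenevskaya and Stipsicz
\cite{MNPS}. Related arguments appear in Honda and Huang's overtwisted orange
\cite{HH} and in the quantitative work of del Pino and Nakamura \cite{dPN}. Our
model is a singular relative of the bordered Legendrian open books of \cite{MNW}.
The page is modeled on almost toric manifolds \cite{Sy}, and the monodromy on the
Lagrangian translations of Hacking and Keating \cite{HK}. We construct both
directly, using Lerman's symplectic cut \cite{Le}. The shift of the torus
coordinates in Lemma \ref{lem:bourgeois} is in the spirit of \cite[\S3]{LMN}.

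\section{Bourgeois contact manifolds}\label{sec:bourgeois}

Throughout, $\Sp^1=\R/2\pi\Z$, and for a complex coordinate $w$ we put
\[
\lambda_w=\tfrac12\im(\bar w\,dw)=\tfrac12|w|^2\,d\arg w .
\]

Let $\alpha$ be a contact form on $M$ adapted to an open book with angle function
$\theta$. Let $\rho$ be a function which is the radial coordinate near the
binding, is nondecreasing across a tubular neighborhood of it, and equals $1$
elsewhere. The Bourgeois structure on $M\times\T^2_{x,y}$ is the kernel of
\[
\alpha+\rho\cos\theta\,dx-\rho\sin\theta\,dy .
\]
Up to isotopy it depends only on the supporting open book \cite{Bo},
\cite[\S2]{LMN}.

\begin{defn}
A \emph{Liouville bundle} is a fiber bundle $E\to\Sp^1_\theta$ with a $1$-form
$\beta$ making each fiber a Liouville domain, together with a fibered collar
$(-\epsilon,0]_s\times Y\times\Sp^1$ of $\partial E$ on which
$\beta=e^s\alpha_Y$ for a fixed contact form $\alpha_Y$ on $Y$.
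\end{defn}

The line field $\ker d\beta$ is a symplectic connection, equal to
$\R\partial_\theta$ on the collar. Its holonomy $\phi$ is therefore a compactly
supported symplectomorphism of a fiber $V$. Let $\widehat E$ be the fiberwise
completion of $E$.

Fix a curve $\gamma=(\gamma_1,\gamma_2):\Sp^1\to\R^2$ winding once around the
origin, with
\[
\det(\gamma,\gamma')>0,\qquad |\gamma|\ge1,\qquad
\gamma(\theta)=(1,\theta)\ \text{ near }\theta=0 .
\]
Let $\Omega$ be the open region it encloses, with coordinates
$\Phi=(\Phi_1,\Phi_2)$. Form a closed manifold
$M=\widehat E\cup(Y\times\Omega)$ by setting $\Phi=e^{-s}\gamma(\theta)$ for
$s>0$. The forms
\begin{equation}\label{eq:xiE}
\begin{aligned}
&\beta+\gamma_1\,dx+\gamma_2\,dy &&\text{on }\widehat E\times\T^2,\\
&\alpha_Y+\Phi_1\,dx+\Phi_2\,dy &&\text{on }Y\times\Omega\times\T^2
\end{aligned}
\end{equation}
differ by the factor $e^s$ on the overlap. They define a hyperplane field $\xi_E$
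on $M\times\T^2$.

\begin{lemma}\label{lem:bourgeois}
$(M\times\T^2,\xi_E)$ is contactomorphic to $\BO(V,\phi)$.
\end{lemma}

\begin{proof}
Take the polar angle of $\gamma$ as the new $\theta$, and replace $\beta$ by
$\beta/|\gamma|$ and $s$ by $s-\log|\gamma|$. This changes neither $\Phi$ nor
$\xi_E$, and it only enlarges the fibers inside their completions. So in this
proof we may assume that $\gamma$ is the unit circle.

Put $R=|\Phi|$. Choose a concave function $\rho(R)$ equal to $2R-R^3$ near $0$
and to $1$ near $R=1$, and extend it by $1$ over $E$. Then $h=\rho/R$ is smooth
on the disk, and $h'<0$ for $R>0$. Consider
\[
\alpha=\rho\beta+K\rho^2\,d\theta .
\]
On $E$ this is $\beta+K\,d\theta$, which is contact for large $K$. On
$Y\times\Omega$ it is $h\alpha_Y+K\rho^2d\theta$, which is contact because
$\big(h(\rho^2)'-h'\rho^2\big)/R>0$. The form $d\alpha$ is symplectic on the
pages, and $\alpha$ restricts to $2\alpha_Y$ on the binding $Y\times\{0\}$. Thus
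$\alpha$ is adapted to the open book with page $V$ and monodromy $\phi$. Near the
binding we use $\rho$ as the radial coordinate.

The functions $(F_1,F_2)=\rho(\cos\theta,\sin\theta)$ are smooth on $M$, and
\[
\alpha+F_1\,dx+F_2\,dy=\rho\beta+F_1\,d(x+KF_2)+F_2\,d(y-KF_1).
\]
The left side becomes Bourgeois' form under $y\mapsto-y$. The right side is the
pullback by a diffeomorphism of $\rho\beta+F_1\,dx+F_2\,dy$, whose kernel is
$\xi_E$.
\end{proof}

\section{A loose Legendrian cone}\label{sec:cone}

\subsection{Prerequisites}

The standard Legendrian unknot is the ``flying saucer'' in a Darboux chart. In
$J^1\R^n$ it has the generating family $s(1-|\mathbf x|^2)-s^3/3$, with fiber
variable $s$.

\begin{theorem}[{\cite[Theorem 1.1]{CMP}}]\label{thm:CMP}
A contact manifold of dimension at least five is overtwisted if and only if its
standard Legendrian unknot is loose.
\end{theorem}

We recall what looseness means in dimension seven. Give $\R_\varphi\times\C_\eta$
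the contact form $d\varphi+\lambda_\eta$, and write $\eta=\eta_1+i\eta_2$. Let
$K_\infty$ be the Legendrian line given by
\[
\eta(\nu)=(\nu^3-\nu)+i(\tfrac13-\nu^2),\qquad
\varphi'(\nu)=-\tfrac12(\nu^4+\tfrac13),\qquad \varphi(0)=0 .
\]
Its front is $(\eta_1,\varphi+\frac12\eta_1\eta_2)$, and the second coordinate
has derivative $-3(\nu^2-\frac13)^2$. So the front is embedded and has two cusps.
It is the standard zigzag.

Murphy's loose chart \cite{Mu} is the product of a box around a zigzag with a
large cube in a cotangent bundle. Accordingly, there are a compact ball
$C\subset\R\times\C$ and a constant $\rho_0$ such that a Legendrian $\Lambda$ in
a contact $7$-manifold $X$ is loose whenever $(X,\Lambda)$ contains a copy of the
pair
\[
\big(C\times[-\rho_0,\rho_0]^4,\ (C\cap K_\infty)\times\{n_1=n_2=0\}\big).
\]
Here the cube has coordinates $(Q_1,n_1,Q_2,n_2)$, and the contact form is
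\begin{equation}\label{eq:product}
d\varphi+\lambda_\eta+n_1\,dQ_1+n_2\,dQ_2 .
\end{equation}
We call such a copy a \emph{loose chart}.

Loose charts are stable. Suppose that Legendrians $\Lambda_r$ converge smoothly,
as graphs, to a Legendrian $L$ in a neighborhood of a loose chart of $L$. In a
Weinstein neighborhood of $L$ they are $1$-jets of functions tending to zero. So
there are contactomorphisms tending to the identity which carry $L$ to
$\Lambda_r$ near the chart. Hence $\Lambda_r$ has a loose chart, close to the
given one, for small $r$.

\subsection{The cone}

Give $\R_\zeta\times\C^3$ the form
$\alpha_0=d\zeta+\lambda_{w_1}+\lambda_{w_2}+\lambda_{w_3}$. On
$\cR=\{w_2w_3\neq0\}$ put $\varrho=\frac12|w_2|^2$ and
\begin{equation}\label{eq:coords}
\begin{gathered}
\varphi=\arg w_2+\arg w_3+\frac{\zeta}{\varrho},\qquad
\eta=\frac{w_1}{\sqrt\varrho},\\
Q_1=\arg w_3,\qquad n_1=\frac{|w_3|^2}{|w_2|^2}-1,\qquad
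Q_2=\log\varrho,\qquad n_2=\frac{\zeta}{\varrho}.
\end{gathered}
\end{equation}
These are global coordinates on $\cR$, with $\varphi,Q_1\in\Sp^1$, $\eta\in\C$,
$n_1>-1$ and $Q_2,n_2\in\R$. In them, $\alpha_0/\varrho$ is the form
\eqref{eq:product}.

Let $\kappa:[0,T]\to(0,\infty)$ be smooth, and suppose that
\begin{equation}\label{eq:TA}
T>2\pi,\qquad A:=\int_0^T\kappa<2\pi .
\end{equation}
The second inequality makes $\cR_A=\{-A<\varphi<0\}$ an embedded open subset of
$\cR$. Consider the Legendrian arc
\[
K_\kappa=\Big\{(\varphi,\eta)=\Big(-\int_0^s\kappa,\
\sqrt{2\kappa(s)}\,e^{is}\Big):0<s<T\Big\}.
\]
It is embedded because $\varphi$ is strictly decreasing along it. Put
\[
L_\kappa=\{(\varphi,\eta)\in K_\kappa,\ n_1=n_2=0\}\subset\cR_A .
\]

\begin{lemma}\label{lem:cone}
$L_\kappa$ has a loose chart in $\cR_A$.
\end{lemma}

\begin{proof}
We deform $K_\kappa$ until it contains a tiny copy of a long piece of $K_\infty$.

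Choose $\nu_0>1$ so that $C$ lies in the slab
$\{\varphi(\nu_0)<\varphi<\varphi(-\nu_0)\}$. Since $\varphi'<0$, the argument of
$\eta(\nu)$ is strictly increasing. It increases by exactly $2\pi$ on $[-1,1]$,
and $\eta_2\le-\frac23$ for $|\nu|\ge1$. Apply the strict contactomorphism
$(\eta_1,\eta_2)\mapsto(k\eta_1,\eta_2/k)$. As $k\to0$, the total turning of the
piece $|\nu|\le\nu_0$ tends to $2\pi$. So for small $k$, and after a rotation,
this piece projects to a polar graph $\sqrt{2\kappa_*(s)}\,e^{is}$ over an
interval $[s_1,s_2]\subset(0,T)$.

For small $\epsilon>0$, extend $\epsilon^2\kappa_*$ to a positive function
$\kappa_1$ on $[0,T]$ which equals $\kappa$ near the endpoints and has integral
$A$. Over $[s_1,s_2]$, the arc $K_{\kappa_1}$ is the image of our piece under
\[
(\varphi,\eta)\mapsto(\epsilon^2\varphi+\mathrm{const},\ \epsilon\eta).
\]
By monotonicity of $\varphi$, the rest of $K_{\kappa_1}$ misses the image of the
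slab. Combine this map with $(Q_j,n_j)\mapsto\epsilon(Q_j,n_j)$. The result
multiplies \eqref{eq:product} by $\epsilon^2$, and gives a loose chart for
$L_{\kappa_1}$ as soon as $\epsilon\rho_0<1$.

It remains to compare $L_\kappa$ with $L_{\kappa_1}$. Write
$\cR_A=W\times T^*\R$, where $W$ has coordinates $(\varphi,\eta,Q_1,n_1)$ and
contact form $\alpha_W=d\varphi+\lambda_\eta+n_1dQ_1$. Linear interpolation from
$\kappa$ to $\kappa_1$ is a compactly supported Legendrian isotopy from
$K_\kappa\times\Sp^1$ to $K_{\kappa_1}\times\Sp^1$ in $W$. Isotopy extension
gives a contactomorphism $G$ of $W$ carrying the first to the second, say with
$G^*\alpha_W=e^f\alpha_W$. Then
\[
(m,Q_2,n_2)\mapsto\big(G(m),Q_2,e^{f(m)}n_2\big)
\]
is a contactomorphism of $\cR_A$ carrying $L_\kappa$ to $L_{\kappa_1}$.
\end{proof}

\section{A criterion for overtwistedness}\label{sec:criterion}

\subsection{The pinched model}

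Let $\cC$ be the manifold of cooriented contact elements of
$\C\times\R\times\Sp^1$. Its points are pairs $(v,u)$, where $v=(q,z,t)$ and
$u=(p,\tau,\mu)\in\C\times\R\times\R$ is a nonzero covector taken up to positive
scale. The contact structure is the kernel of
\[
u\cdot dv=\re(\bar p\,dq)+\tau\,dz+\mu\,dt .
\]
On $\{\tau>0\}$, normalize $\tau=1$ and put
\[
b=\bar p+\tfrac i2\bar q,\qquad w_3=p+\tfrac i2q,\qquad
\zeta=z+\tfrac12\re(\bar pq).
\]
Since $\lambda_b+\lambda_{w_3}=\frac12\re(\bar p\,dq-\bar q\,dp)$, the contact
form becomes $d\zeta+\lambda_b+\lambda_{w_3}+\mu\,dt$. Let
\[
\cZ=\{\tau>0,\ 2\mu+|b|^2\le0\}.
\]
Where $2\mu+|b|^2>0$, define
\begin{equation}\label{eq:cut}
w_1=\sqrt{2\mu+|b|^2}\;e^{it},\qquad w_2=b\,e^{-it}.
\end{equation}
Then $\lambda_b+\mu\,dt=\lambda_{w_1}+\lambda_{w_2}$. So
$\Psi=(\zeta,w_1,w_2,w_3)$ is a contactomorphism from $\{\tau>0\}\setminus\cZ$
onto $\{w_1\neq0\}\subset\R\times\C^3$.

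The set
\[
\cP=\{q=0,\ z=0,\ \mu\ge0\}\subset\cC
\]
is a circle of Legendrian $3$-disks. It meets $\cZ$ in the circle where
$u=(0,1,0)$. The only limit points of $\cZ$ outside $\cZ$ have $u=(0,0,-1)$, so
$\cZ$ is closed in every small neighborhood of $\cP$.

\begin{defn}\label{def:model}
A contact $7$-manifold $X$ \emph{contains the pinched model} if there are a small
open neighborhood $\cO$ of $\cP$, an open neighborhood $\cB$ of
$0\in\R\times\C^3$, and contact embeddings
\[
\Theta:\cO\setminus\cZ\to X,\qquad \Xi:\cB\to X
\]
with the following properties.
\begin{enumerate}
\item On $\cB\cap\{w_1\ne0\}$, the map $\Theta\circ\Psi^{-1}$ is defined and
equals $\Xi$.
\item The image of $\Theta$ is disjoint from $\Xi(\cB\cap\{w_1=0\})$.
\end{enumerate}
\end{defn}

Thus in $X$ the circle $\cP\cap\cZ$ is pinched to the point $\Xi(0)$. The two
properties imply that every subset $\Lambda\subset\cO\setminus\cZ$ satisfies
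\begin{equation}\label{eq:trace}
\Xi^{-1}(\Theta(\Lambda))=\cB\cap\Psi(\Lambda\cap\{\tau>0\}).
\end{equation}

\begin{prop}\label{prop:criterion}
A contact $7$-manifold which contains the pinched model is overtwisted.
\end{prop}

This follows from Theorem \ref{thm:CMP} and Lemmas \ref{lem:unknot} and
\ref{lem:loose} below.

\subsection{A long unknot}

We choose three constants in turn. First, $\delta\in(0,\frac1{10})$ is small
depending on $\cO$. Next, $T\in(2\pi,7)$ is so close to $2\pi$ that
\[
A:=T-2\arctan(\delta T/2)<2\pi .
\]
Finally, $r\in(0,\frac1{10})$ is small depending on $\delta$, $T$ and $\cB$. Put
\[
e=(0,-\delta-r^3,1)\in\C\times\R\times\R,\qquad I=[-r^4,\,T+r^4].
\]
Call a smooth function $\sigma:I\to\R$ \emph{admissible} if
$-|e|<\sigma'\le\delta$ in the interior of $I$, while $\sigma'=-|e|$ and
$\sigma''\ne0$ at both endpoints. The admissible functions form a convex set. For
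admissible $\sigma$ and $0<h\le1$, define
\[
\Lambda(\sigma,h)=\big\{\big(h(se+\sigma(s)u),\,u\big):
s\in I,\ |u|=1,\ e\cdot u+\sigma'(s)=0\big\}
\]
in the universal cover $\R^4\times S^3$ of $\cC$.

This is an embedded Legendrian sphere. Indeed, the parameters $(s,u)$ form a
regular level set, made of a round $2$-sphere for each interior $s$ and of one
point for each endpoint. On it, $u\cdot dv=h(e\cdot u+\sigma')\,ds=0$. The
parametrization is an injective immersion because $|\sigma'|<|e|$ in the interior
of $I$, and because $ds$ vanishes on the tangent spaces at the two poles.

Fix an admissible $\sigma$ with $\sigma(s)=\delta s$ on $[0,T]$. Since
$|\sigma'-\delta|\le3$, we have
\begin{equation}\label{eq:sigma}
|\sigma(s)-\delta s|\le3r^4\quad\text{on }I .
\end{equation}

\begin{lemma}\label{lem:unknot}
$\Lambda(\sigma,1)$ projects to an embedded sphere
$\Lambda\subset\cO\setminus\cZ$, and $\Theta(\Lambda)$ is Legendrian isotopic to
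the standard unknot.
\end{lemma}

\begin{proof}
We first shrink $h$ from $1$ toward $0$. There are three things to check.

\emph{Each $\Lambda(\sigma,h)$ embeds in $\cC$.} Suppose that $(s,u)$ and
$(s',u)$ have the same image, where $\Delta s=s-s'>0$. Put
$\Delta\sigma=\sigma(s)-\sigma(s')$. Then $h(\Delta s\,e+\Delta\sigma\,u)$ is a
nonzero element of $\{0\}\times\{0\}\times2\pi\Z$. Its length is less than
$4\Delta s$, so $\Delta s>1$. Its $z$-component vanishes, so \eqref{eq:sigma}
gives
\[
(\delta+r^3)\Delta s\le|\Delta\sigma|\le\delta\,\Delta s+6r^4 .
\]
Hence $r^3<6r^4$, which is false.

\emph{The spheres lie in $\cO$.} All their covectors lie in the cap
\[
B=\{u:e\cdot u\ge-\delta|u|\}.
\]
On $B$ we have $\mu\ge-(2\delta+r^3)|u|$. The coordinates $q$ and $z$ are
$O(\delta+r^3)$. So the spheres, and also the disk $\{v=0\}\times B$, lie in
$\cO$ when $\delta$ and $r$ are small.

\emph{They avoid $\cZ$.} Take a point of one of the spheres, or of that disk,
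with $\tau>0$, and normalize $\tau=1$. There $q$ is a real multiple of $p$, so
$|b|\ge|p|$. If the point were in $\cZ$, we would have $\mu\le0$ and
$|p|^2\le2|\mu|$, hence $|u|\le1+|\mu|$. Then
\[
e\cdot u+\delta|u|\le-|\mu|-\delta-r^3+\delta(1+|\mu|)<0,
\]
contradicting $u\in B$.

So $\Lambda$ is Legendrian isotopic in $\cO\setminus\cZ$ to $\Lambda(\sigma,h)$
for arbitrarily small $h$. Now interpolate linearly from $\sigma$ to an
admissible cubic $\sigma_1$ with
\[
\sigma_1'(s)=-|e|+\epsilon(s+r^4)(T+r^4-s),\qquad 0<\epsilon\ll1 .
\]
For small $h$, this isotopy stays in a small neighborhood of the compact disk
$\{v=0\}\times B$. It therefore consists of embedded spheres in
$\cO\setminus\cZ$.

Under the hodograph identification $\R^4\times S^3\cong J^1S^3$, the sphere
$\Lambda(\sigma_1,h)$ has the generating family $h(s\,e\cdot u+\sigma_1(s))$.
Center $s$ at the midpoint of $I$, and let $2\ell$ be the length of $I$. Up to
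adding a function of $u$, the family becomes
\[
h\Big(s\big(\epsilon\ell^2-(|e|-e\cdot u)\big)-\epsilon s^3/3\Big).
\]
The function $|e|-e\cdot u$ has a nondegenerate minimum $0$ at $e/|e|$. In Morse
coordinates for it, we see a rescaled flying saucer. This lies in a Darboux ball
when $\epsilon$ and $h$ are small.
\end{proof}

\subsection{The unknot near the pinch}

\begin{lemma}\label{lem:loose}
For small $r$, the sphere $\Theta(\Lambda)$ is loose.
\end{lemma}

\begin{proof}
Put
\[
\kappa(s)=1-\frac{\delta}{1+\delta^2s^2/4},\qquad\text{so that}\qquad
\int_0^s\kappa=s-2\arctan(\delta s/2).
\]
Our choice of $T$ gives \eqref{eq:TA}. Let $\Lambda_r$ be the image of
$\Psi(\Lambda\cap\{\tau>0\})$ under the contact dilation
$(\zeta,w)\mapsto(r^{-2}\zeta,r^{-1}w)$. We show that $\Lambda_r$ converges to
$L_\kappa$ on compact subsets of $\cR_A$ as $r\to0$. Note that among the
coordinates \eqref{eq:coords}, the dilation changes only $Q_2$.

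Normalize $\tau=1$ and put $N=|u|=\sqrt{1+|p|^2+\mu^2}$. On $\Lambda$ we have
\[
q=\frac{\sigma p}{N},\qquad z=-(\delta+r^3)s+\frac\sigma N,\qquad
t=s+\frac{\sigma\mu}{N}.
\]
Consequently
\begin{equation}\label{eq:onLambda}
\begin{gathered}
w_2=\Big(1+\frac{i\sigma}{2N}\Big)\bar p\,e^{-it},\qquad
w_3=\Big(1+\frac{i\sigma}{2N}\Big)p,\\
\zeta=-(\delta+r^3)s+\sigma\,\frac{1+|p|^2/2}{N}.
\end{gathered}
\end{equation}

Fix a compact set $\mathcal K\subset\cR_A$, and consider the points of $\Lambda$
whose dilated image lies in $\mathcal K$. Write $p=rp'$ and $\mu=r^2\mu'$. By
\eqref{eq:onLambda} and the identity $2\mu=|w_1|^2-|w_2|^2$, the variable $p'$
stays in a compact subset of $\C\setminus\{0\}$, and $\mu'$ stays bounded. So
$N=1+\frac12|p|^2+O(r^4)$. With \eqref{eq:sigma} this gives $\zeta=O(r^3)$, and
therefore
\[
n_1=0,\qquad n_2=O(r),\qquad \varphi=-s+2\arctan(\delta s/2)+O(r).
\]
If $s\in I\setminus[0,T]$, then $\varphi$ is within $O(r)$ of $0$ or of $-A$. For
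small $r$ this cannot happen in $\mathcal K$. So only $s\in[0,T]$ contributes.

For such $s$ we have $\sigma=\delta s$, and the equation defining $\Lambda$ is
$\mu-\delta-r^3+\delta N=0$. Its left side is strictly increasing in $\mu$. After
division by $r^2$ it reads
\[
\mu'-r+\delta\,\frac{|p'|^2+r^2\mu'^2}{N+1}=0 .
\]
So $\mu'$ is a single-valued function of $(p',r)$. It is smooth down to $r=0$,
where it equals $-\frac\delta2|p'|^2$. The coordinates \eqref{eq:coords} of the
dilated point are then smooth functions of $(s,p',r)$ down to $r=0$. Using
$\frac12|\eta|^2=1+2\mu/|w_2|^2$ and $\arg\eta=t$, we find at $r=0$ that
\[
\begin{gathered}
\varphi=-\int_0^s\kappa,\qquad \eta=\sqrt{2\kappa(s)}\,e^{is},\qquad
n_1=n_2=0,\\
Q_1=\arg p'+\arctan(\delta s/2),\qquad
Q_2=\log\big(\tfrac12|p'|^2(1+\delta^2s^2/4)\big).
\end{gathered}
\]
This is a parametrization of $L_\kappa$ by $(0,T)\times(\C\setminus\{0\})$. Hence
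near $\mathcal K$, the whole of $\Lambda_r$ is a single graph over $L_\kappa$,
converging smoothly to it.

By Lemma \ref{lem:cone} and the stability of loose charts, $\Lambda_r$ has a
loose chart inside a fixed compact set for all small $r$. Undoing the dilation
moves this chart into $\cB$ when $r$ is small. By \eqref{eq:trace}, its image
under $\Xi$ is a loose chart for $\Theta(\Lambda)$.
\end{proof}

\section{A Liouville bundle with three nodes}\label{sec:page}

\subsection{A domain in $T^*\T^2$}

Write $T^*\T^2=\T^2\times\R^2$, with momenta $P=(P_1,P_2)$ and canonical form
$\can$. We use three positively oriented integral coordinate systems on $\R^2$:
\[
(a_1,\mu_1)=(P_1,P_2),\quad (a_2,\mu_2)=(-P_2,P_1),\quad
(a_3,\mu_3)=(P_1,P_1+P_2).
\]
Let $(\vartheta_j,t_j)$ be the dual angles, so that
$\can=a_j\,d\vartheta_j+\mu_j\,dt_j$. Each integral linear function of $P$
generates a $2\pi$-periodic flow by translations of $\T^2$. For example, $a_j$
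generates $\partial_{\vartheta_j}$ and $\mu_j$ generates $\partial_{t_j}$.

Fix a large $c\in2\pi\Z$, and consider the parallelograms
\[
\begin{aligned}
\Delta_j&=\{-1\le a_j\le c+4,\ -\tfrac14\le\mu_j\le4\},\\
\square_j&=\{|a_j-c|\le3,\ -\tfrac14\le\mu_j\le3\}\subset\Delta_j .
\end{aligned}
\]
The $\Delta_j$ contain the origin in their interiors, and they point in the
directions $(1,0)$, $(0,-1)$ and $(1,-1)$. Since $c$ is large, $\square_j$ misses
$\Delta_i$ for $i\ne j$. Let $\Delta$ be the union of the $\Delta_j$, with
corners rounded away from the $\square_j$ so that $\partial\Delta$ is transverse
to the radial vector field. Then $(\T^2\times\Delta,\can)$ is a Liouville domain.

The curve $\partial\Delta$ contains the edges
$I_j=\square_j\cap\{\mu_j=-\frac14\}$. In counterclockwise order it consists of
arcs
\[
I_1,\ J_{12},\ I_2,\ J_{23},\ I_3,\ J_{31},
\]
and $a_j$ increases along $I_j$. Every ray from the origin in the closed
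half-plane $\{P_2\ge0\}$ meets the interior of $J_{12}$.

\subsection{Inserting a node}\label{sec:node}

Given $j$ and an angle $\omega\in\Sp^1$, we modify the domain over $\square_j$.
Drop the index $j$ from the coordinates, and put
\[
b=(a-c)+i(\vartheta-\omega)\qquad\text{for }|\vartheta-\omega|<\pi .
\]
Let $\chi$ be a cutoff function equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. Define
\begin{equation}\label{eq:f}
f=-\chi(|b|)\,\chi(\mu)\,\big(c+\tfrac12\re b\big)\im b ,
\end{equation}
and replace $\can$ by $\can+df$. On $\{|b|<1,\ \mu<1\}$ the new form is
$\lambda_b+\mu\,dt$.

Now remove the set $\{2\mu+|b|^2\le0\}$, on which $|b|^2\le\frac12$. Glue in
\[
\big\{(w_1,w_2)\in\C^2:\ |w_2|<1,\
-\tfrac14\le\tfrac12(|w_1|^2-|w_2|^2)<1\big\}
\]
along its subset $\{w_1\ne0\}$, using the formulas \eqref{eq:cut}. This is a
symplectic cut. The result is again a compact manifold with boundary, and our
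$1$-form extends over it as $\lambda_{w_1}+\lambda_{w_2}$. We call the point
$w=0$ the \emph{node}.

The rotation $\partial_t$ extends as $(e^{it}w_1,e^{-it}w_2)$, and $\mu$ extends
as $\frac12(|w_1|^2-|w_2|^2)$. The new form $\lambda$ is invariant and satisfies
$\lambda(\partial_t)=\mu$. So its Liouville field $Z$ satisfies $d\mu(Z)=\mu$,
and points outward along $\{\mu=-\frac14\}$. Hence we still have a Liouville
domain.

Let $Y^j(\omega)$ be the part $\{\mu=-\frac14,\ |a-c|\le3\}$ of its boundary,
including the glued-in points. Near its two ends it is unmodified. Translation in
$\vartheta$, extended by the identity in the coordinates $(w_1,w_2)$, is a strict
contactomorphism
\[
R_j^\omega:Y^j(0)\to Y^j(\omega).
\]

\begin{lemma}\label{lem:action}
There is a $2\pi$-periodic flow $G_j$ of strict contactomorphisms of $Y^j(0)$
which is generated by $\partial_\vartheta$ near $a=c-3$ and by
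$\partial_\vartheta+\partial_t$ near $a=c+3$.
\end{lemma}

\begin{proof}
The field $\partial_t$ generates a free circle action on $Y^j(0)$, and the Reeb
field is $-4\partial_t$. The quotient $S$ is the annulus
$[c-3,c+3]\times\Sp^1$ with the disk $|b|^2\le\frac12$ collapsed to a point. It
is a smooth annulus, with coordinate $w_1w_2$ near that point. The form
$d\lambda$ descends to an area form on $S$ of total area
\[
12\pi-\tfrac\pi2=2\pi\big(6-\tfrac14\big).
\]
By Moser's theorem there is an area-preserving diffeomorphism
\[
(\bar a,\bar\vartheta):S\to[c-3,\,c+3-\tfrac14]\times\Sp^1
\]
equal to $(a,\vartheta)$ near the first boundary circle and to
$(a-\frac14,\vartheta)$ near the second.

Let $G_j$ be the contact flow with Hamiltonian $\bar a$. It preserves $\lambda$,
commutes with $\partial_t$, and covers rotation in $\bar\vartheta$. It has the
stated form near the ends, because there $\lambda(\partial_\vartheta)=a$ and
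$\lambda(\partial_\vartheta+\partial_t)=a-\frac14$. Its time-$2\pi$ map covers
the identity of $S$ and preserves $\lambda$, so it rotates all fibers by the same
angle. This angle is zero, as we see near the first end.
\end{proof}

\subsection{Trivializing the boundary}

For $\theta\in\Sp^1$, let $V_\theta$ be obtained from $\T^2\times\Delta$ by
inserting all three nodes, at the angles $\omega_j=k_j\theta$. The integers $k_j$
are given in the table below. The $V_\theta$ are the fibers of a smooth bundle
$E\to\Sp^1$.

\begin{lemma}\label{lem:boundary}
There is a smooth family of strict contactomorphisms
$\psi_\theta:\partial V_0\to\partial V_\theta$, $\theta\in\Sp^1$, equal to the
identity on $\T^2\times J_{12}$.
\end{lemma}

\begin{proof}
Let $H_j^t$ denote rotation of $t_j$ by the angle $t$. On $Y^j(0)$ put
\[
\psi_\theta=R_j^{k_j\theta}\circ G_j^{l_j\theta}\circ H_j^{m_j\theta}.
\]
By Lemma \ref{lem:action}, near the initial end of $I_j$ this is the
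time-$\theta$ flow of $(k_j+l_j)a_j+m_j\mu_j$. Near the final end it is the
time-$\theta$ flow of that function plus $l_j\mu_j$. We choose the integers as
follows.
\[
\begin{array}{c|ccc|cc}
j&k_j&l_j&m_j&\text{initial end}&\text{final end}\\ \hline
1&1&-1&1&P_2&0\\
2&1&-1&0&0&-P_1\\
3&-2&1&0&-P_1&P_2
\end{array}
\]
Over $J_{12}$, $J_{23}$ and $J_{31}$, let $\psi_\theta$ be the time-$\theta$ flow
of $0$, $-P_1$ and $P_2$ respectively. By the table, the six definitions fit
together. Each is strict and $2\pi$-periodic in $\theta$.
\end{proof}

Put $Y=\partial V_0$, with its contact form $\alpha_Y$. The maps $\psi_\theta$
and the fiberwise Liouville flow give a collar
$(-\epsilon,0]\times Y\times\Sp^1$ of $\partial E$, on whose fibers the Liouville
form is $e^s\alpha_Y$. Extensions of the fiberwise forms to $1$-forms on $E$ can
be patched with a partition of unity. So we may choose an extension $\beta$ such
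that
\begin{enumerate}
\item $\beta=e^s\alpha_Y$ on a collar, and
\item $\beta=\lambda_{w_1}+\lambda_{w_2}$ near the circle swept out by the first
node.
\end{enumerate}
Then $(E,\beta)$ is a Liouville bundle with $4$-dimensional fibers.

\section{Overtwistedness}\label{sec:proof}

\subsection{The pinched model in the Bourgeois manifold}

Let $X=(M\times\T^2,\xi_E)$ for the bundle just constructed. From now on
$a,\mu,\vartheta,t,b,f$ refer to the first node. Since $k_1=1$, we have
$b=(a-c)+i(\vartheta-\theta)$.

\begin{prop}\label{prop:contains}
$X$ contains the pinched model.
\end{prop}

\begin{proof}
\emph{Step 1: part of $X$ lies in $S^*\T^4$.} For small $\epsilon_0>0$, the
region
\[
U=\{\mu>-\epsilon_0(1+|a|)\}\subset\R^2
\]
misses $\square_2$, $\square_3$ and $I_1$. Its points outside the interior of
$\Delta$ lie on rays through the interior of $J_{12}$. Over $J_{12}$ the map
$\psi_\theta$ is the identity. Hence $\widehat E$ contains the open set
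\[
E'=(\Sp^1_\theta\times\T^2\times U)\setminus\cZ',\qquad
\cZ'=\{|b|<1,\ 2\mu+|b|^2\le0\}.
\]
On it we have
\[
\beta=\can+df+g\,d\theta
\]
for some function $g$, where $df$ is now the differential on the total space.
Both $f$ and $g$ vanish outside $\Delta$.

As $\det(\gamma,\gamma')>0$, there is a unique map $\mathbf k:E'\to\R^2$ with
\[
\gamma\cdot\mathbf k=f,\qquad \gamma'\cdot\mathbf k=-g .
\]
It satisfies $\gamma\cdot d\mathbf k=df+g\,d\theta$. In the coordinates
$(\tilde x,\tilde y)=(x,y)+\mathbf k$, the first form in \eqref{eq:xiE} is
therefore
\[
a\,d\vartheta+\mu\,dt+\gamma_1\,d\tilde x+\gamma_2\,d\tilde y .
\]
So $E'\times\T^2$ is contactomorphic to an open subset of $S^*\T^4$, with base
coordinates $(\vartheta,t,\tilde x,\tilde y)$ and covector $(a,\mu,\gamma(\theta))$.

Because $\mathbf k=0$ outside $\Delta$, this identification extends across the
binding, over the directions of $J_{12}$ which lie in $U$ at infinity. There the
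covector is $(a,\mu,\Phi)$ with $(a,\mu)\in J_{12}$. We have thus identified an
open subset of $X$ with the complement of $\cZ'\times\T^2$ in an open
neighborhood of $\{\mu\ge0\}\subset S^*\T^4$.

\emph{Step 2: the embedding $\Theta$.} Write covectors of $\T^4$ as
$(a,\mu,\Phi_1,\Phi_2)$. Near the circle $\{\vartheta=\tilde x=\tilde y=0\}$ in
$\T^4$, use the base coordinates
\[
q=\vartheta+i\tilde y,\qquad
z=\tilde x+c\vartheta+\tfrac12\vartheta\tilde y,\qquad t .
\]
The dual coordinates are $\mu$ and
\[
\tau=\Phi_1,\qquad
p=\big(a-c\Phi_1-\tfrac12\tilde y\,\Phi_1\big)
+i\big(\Phi_2-\tfrac12\vartheta\,\Phi_1\big).
\]
They identify a neighborhood of $\cP$ in $\cC$ with a neighborhood of
$\{\vartheta=\tilde x=\tilde y=0,\ \mu\ge0\}$.

A point of $\cZ'\times\T^2$ lying in $\cP$ has $\mu=0$ and $b=0$, hence $a=c$ and
$\theta=\vartheta=0$. These points form the circle $\cP\cap\cZ$. Near that circle
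$\gamma(\theta)=(1,\theta)$, so $\tau=1$, and the formulas above give
\begin{equation}\label{eq:match}
\bar p+\tfrac i2\bar q=(a-c)+i(\vartheta-\theta),\qquad
p+\tfrac i2q=(a-c-\tilde y)+i\theta .
\end{equation}
The first identity says that the function $b$ of \S\ref{sec:criterion} agrees
with that of \S\ref{sec:node}. So $\cZ'\times\T^2$ and $\cZ$ coincide near the
circle, and hence throughout a small neighborhood $\cO$ of $\cP$. Step 1 now
gives a contact embedding $\Theta:\cO\setminus\cZ\to X$.

\emph{Step 3: the embedding $\Xi$.} Near the first node and $\theta=x=y=0$, the
manifold $X$ has coordinates $(w_1,w_2,\theta,x,y)$ and contact form
\[
\lambda_{w_1}+\lambda_{w_2}+dx+\theta\,dy .
\]
The substitution
\begin{equation}\label{eq:darboux}
w_3=-y+i\theta,\qquad \zeta=x+\tfrac12\theta y
\end{equation}
turns this into $\alpha_0$. Let $\Xi:\cB\to X$ be the resulting Darboux chart,
with $\cB$ small. The points with $w_1=0$ are the glued-in ones, which are not in
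the image of $\Theta$. This is property (2) of Definition \ref{def:model}.

Where $w_1\ne0$ we have
\[
\beta=\lambda_b+\mu\,dt=\can+df-a\,d\theta .
\]
So $g=-a$ and $\mathbf k=(f-\theta a,\,a)$. Since $c\in2\pi\Z$, this gives
\[
\tilde x=x+f-\theta a,\qquad \tilde y=y+a-c .
\]
By \eqref{eq:match}, we get $p+\frac i2q=-y+i\theta$. By \eqref{eq:f}, here
$f=-\frac12(a+c)(\vartheta-\theta)$, and substituting gives
\[
z+\tfrac12\re(\bar pq)=x-\tfrac12(a-c)\theta+\tfrac12\theta\tilde y
=x+\tfrac12\theta y .
\]
So the coordinates $w_3$ and $\zeta$ of $\Psi$ are those of \eqref{eq:darboux}.
The coordinates $w_1$ and $w_2$ are given by \eqref{eq:cut} in both descriptions.
Hence $\Xi=\Theta\circ\Psi^{-1}$ on $\cB\cap\{w_1\ne0\}$, which is property (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:bourgeois}, $X$ is the Bourgeois contact manifold
$\BO(V,\phi)$, where $V=V_0$ and $\phi$ is the holonomy of $(E,\beta)$. It is
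overtwisted by Propositions \ref{prop:contains} and \ref{prop:criterion}.
\end{proof}

\subsection{The contact homology argument}

This subsection is commentary, and nothing above depends on it.

An overtwisted disk lifts to every cover. So in our example the cover
$M\times\Sp^1\times\R$ is overtwisted, whereas \cite[\S7]{AZ} claims that its
contact homology is nonzero. We believe the fault lies in the proof of
\cite[Proposition 7.5]{AZ}.

That proof applies the algebraic Giroux criterion of \cite{Av} to one gluing map,
$\psi_{\delta_1}$, using auxiliary data transported by another, $\psi_{\BO}$. The
justification is that both maps pull the contact form back to the same form.
However, the criterion also requires the gluing to respect the almost complex
structures and perturbations, and the two maps act differently on these. For
instance, if $\phi$ preserves the Liouville form, then $\psi_{\delta_1}$ is the
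identity and retains nothing of $\phi$. The map comparing two choices of data can
have constant terms. It therefore need not preserve the property that an
augmentation vanishes on all generators.

Heuristically, these constant terms count holomorphic planes of index $-1$ which
occur in a path of almost complex structures on $V$ from $J$ to $\phi^*J$. Our
example was designed to produce one. The axis $\{w_2=0\}$ through the first node
extends to a plane asymptotic to an orbit of $\partial_{t_1}$. Such Reeb orbits
come in a circle parametrized by $\vartheta_1$. As $\theta$ makes one turn, the
asymptote of the plane passes each of them exactly once.

\begin{thebibliography}{MNPS}

\bibitem[Av]{Av} R. Avdek, \emph{An algebraic generalization of Giroux's
criterion}, arXiv:2307.09068.

\bibitem[AZ]{AZ} R. Avdek and Z. Zhou, \emph{Bourgeois' contact manifolds are
tight}, arXiv:2404.16311.

\bibitem[BEM]{BEM} M. S. Borman, Y. Eliashberg and E. Murphy, \emph{Existence and
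classification of overtwisted contact structures in all dimensions}, Acta Math.
215 (2015).

\bibitem[Bo]{Bo} F. Bourgeois, \emph{Odd dimensional tori are contact manifolds},
Int. Math. Res. Not. (2002).

\bibitem[BGM]{BGM} J. Bowden, F. Gironella and A. Moreno, \emph{Bourgeois contact
structures: tightness, fillability and applications}, Invent. Math. 230 (2022).

\bibitem[CMP]{CMP} R. Casals, E. Murphy and F. Presas, \emph{Geometric criteria
for overtwistedness}, J. Amer. Math. Soc. 32 (2019).

\bibitem[dPN]{dPN} \'A. del Pino and L. Nakamura, \emph{The size of an
overtwisted disk}, arXiv:2610.35755.

\bibitem[HK]{HK} P. Hacking and A. Keating, \emph{Symplectomorphisms of some
Weinstein 4-manifolds}, arXiv:2112.06797.

\bibitem[HMP]{HMP} L. Hern\'andez-Corbato, L. Mart\'in-Merch\'an and F. Presas,
\emph{Tight neighborhoods of contact submanifolds}, J. Symplectic Geom. 18
(2020).

\bibitem[HH]{HH} K. Honda and Y. Huang, \emph{Bypass attachments in
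higher-dimensional contact topology}, arXiv:1803.09142.

\bibitem[Le]{Le} E. Lerman, \emph{Symplectic cuts}, Math. Res. Lett. 2 (1995).

\bibitem[LMN]{LMN} S. Lisi, A. Marinkovi\'c and K. Niederkr\"uger, \emph{On
properties of Bourgeois contact structures}, Algebr. Geom. Topol. 19 (2019).

\bibitem[MNW]{MNW} P. Massot, K. Niederkr\"uger and C. Wendl, \emph{Weak and
strong fillability of higher dimensional contact manifolds}, Invent. Math. 192
(2013).

\bibitem[Mu]{Mu} E. Murphy, \emph{Loose Legendrian embeddings in high dimensional
contact manifolds}, arXiv:1201.2245.

\bibitem[MNPS]{MNPS} E. Murphy, K. Niederkr\"uger, O. Plamenevskaya and A. I.
Stipsicz, \emph{Loose Legendrians and the plastikstufe}, Geom. Topol. 17 (2013).

\bibitem[Sy]{Sy} M. Symington, \emph{Four dimensions from two in symplectic
topology}, Proc. Sympos. Pure Math. 71 (2003).

\end{thebibliography}

\end{document}
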